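# Stable commutator length of a separating Dehn twist

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

To write a power of a Dehn twist as a product of $h$ commutators is to build a Lefschetz fibration over a genus $h$ surface with all of its critical points in one fiber. Inequalities between Chern numbers therefore give lower bounds for the stable commutator length $\operatorname{scl}(x)=\lim \operatorname{cl}(x^m)/m$. In this way Endo and Kotschick [EK] deduced from Li's symplectic Parshin–Arakelov inequality [L] that separating twists have positive stable commutator length. The exact value has been pursued since then ([Mo], [CMS], [MY]). To our knowledge it has not been found for any separating twist on a closed surface, even in genus two.

Let $\mathcal H_g$ be the hyperelliptic mapping class group of genus $g\ge 2$. Let $\tau_j\in\mathcal H_g$ be the Dehn twist about an invariant separating curve that bounds a subsurface of genus $j$.

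**Theorem 1.** For every $g\geq 2$,
$$\operatorname{scl}_{\mathcal H_g}(\tau_1)=\frac{3}{2g+1}.$$
In particular, a separating Dehn twist in the mapping class group of the closed genus two surface has stable commutator length $3/5$. For $1\le j\le g-1$,
$$\operatorname{scl}_{\mathcal H_g}(\tau_j)\ \ge\ \frac{8j(g-j)-(2g+1)}{(2g+1)(2g-3)}.$$

For every $g$ and $j$, this is more than three times the lower bound $j(g-j)/(g(2g+1))$ that Monden [Mo] obtained from the signature. Calegari, Monden and Sato [CMS] used $\omega$-signatures to compute the stable commutator length of some other elements of $\mathcal H_g$. Upper bounds for separating twists are due to Monden and Yoshihara [MY], and we claim no priority for the upper bound when $g=2$. We do not determine the value for $2\le j\le g-2$, nor in the full mapping class group when $g\ge3$.

The same argument bounds the number of vanishing cycles of a hyperelliptic fibration.

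**Theorem 2.** Consider a semistable hyperelliptic Lefschetz fibration of genus $g\ge2$ over a genus $h$ surface. Suppose it has $s\ge 1$ singular fibers, $N_0$ nonseparating vanishing cycles and $N_1$ separating ones. Then
$$N_0+12N_1\le(4g+2)(2h-2+s).$$
For each $g$, equality occurs with $N_1>0$.

Bogomolov, Katzarkov and Pantev [BKP] proved $N_0\le(4g+2)s$ over the sphere, assuming that there is a section and that $N_1=0$. Beauville [B2] proved $N_0+N_1\le(4g+2)(2h-2+s)$ for holomorphic semistable fibrations.

Our method comes from [L]. There the canonical class is represented by a Taubes curve, and the curve is projected to the base. Kneser's inequality says that the total ramification is nonnegative, and adjunction turns this into an inequality between Chern numbers. We apply this scheme to the sphere bundle obtained by dividing out the hyperelliptic involution. The curve is now the zero set of a family of quadratic differentials on the fibers, and it is supplied by the Hubbard–Masur theorem instead of Taubes's. We show that its branch points over the base all have the same sign. Counting them with a discriminant takes the place of adjunction, and produces a quasimorphism whose defect we can determine exactly.

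Several related ideas should be credited. Our cocycle is modelled on the Maslov cocycle [BG], and its monotonicity was suggested by forward mutation in cluster theory [KQ]. Zeros of differentials are used as multisections of surface bundles in [H], and the discriminant of quadratic differentials is studied in [KZ]. The examples in §3 and §4 adapt Beauville's construction of hyperelliptic families from graphs of rational maps [B1].

In §2 we collect what we need about quasimorphisms and quadratic differentials. Theorem 1 is proved in §3, and Theorem 2 in §4.

## §2. Quasimorphisms and quadratic differentials

**Definition 2.1.** A function $\varphi$ from a group to $\mathbb R$ is a quasimorphism if its defect $D(\varphi)=\sup|\varphi(xy)-\varphi(x)-\varphi(y)|$ is finite. It is homogeneous if $\varphi(x^m)=m\varphi(x)$ for all $m\in\mathbb Z$.

The following facts are in [C, Chapter 2]. A homogeneous quasimorphism is invariant under conjugation, is additive on commuting elements, and satisfies $|\varphi([x,y])|\le D(\varphi)$. For any quasimorphism $\varphi_0$, the limit $\lim\varphi_0(x^m)/m$ is a homogeneous quasimorphism with defect at most $2D(\varphi_0)$.

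**Theorem 2.2** ([Ba]). In a group with finite abelianization,
$$\operatorname{scl}(x)=\sup_\varphi \frac{|\varphi(x)|}{2D(\varphi)},$$
where $\varphi$ runs over the nonzero homogeneous quasimorphisms.

**Lemma 2.3.** Suppose $[x_1,y_1]\cdots[x_h,y_h]f_1\cdots f_s=1$ with $h+s\ge2$. Then every homogeneous quasimorphism satisfies
$$\Big|\sum\varphi(f_i)\Big|\le(2h-2+s)D(\varphi).$$

*Proof.* The last of the $h+s$ factors is the inverse of the product of the others. So the sum of $\varphi$ over all the factors has absolute value at most $(h+s-2)D(\varphi)$. Each commutator contributes at most $D(\varphi)$ in absolute value, and the lemma follows.

From now on $n=2g+2\geq 6$, and $\Gamma$ is the mapping class group of the sphere with $n$ unordered marked points. Write $t_k\in\Gamma$ for a right-handed twist about a curve enclosing $k$ marked points. Write $\sigma$ for a half twist, so that $\sigma^2=t_2$. These elements are well defined up to conjugacy.

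By Birman and Hilden [BH], $\Gamma=\mathcal H_g/\langle\iota\rangle$, where $\iota$ is the hyperelliptic involution, and $\mathcal H_2$ is the whole genus two mapping class group. Both $\mathcal H_g$ and $\Gamma$ have finite abelianization. Under the quotient map:

- the twist about an invariant nonseparating curve goes to $\sigma$;
- $\tau_j$ goes to $t_{2j+1}^2$;
- the product of the twists about two disjoint, nonisotopic curves exchanged by $\iota$ goes to $t_k$, with $k$ even and $4\le k\le n-4$.

Since $\iota$ is central and of finite order, $\mathcal H_g$ and $\Gamma$ have the same homogeneous quasimorphisms, with the same defects.

Let $\mathcal T$ be the Teichmüller space of the marked sphere. Let $\mathcal Q\to\mathcal T$ be the bundle of nonzero quadratic differentials that are holomorphic except for at most simple poles at the marked points. A differential is *principal* if it has $n$ simple poles and $n-4$ simple zeros. Principal differentials form an open dense subset of $\mathcal Q$.

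A *saddle connection* of $q$ is a straight segment whose ends are zeros or marked points, with no such point in its interior. The *critical graph* of $q$ is the union of its zeros, the marked points and the vertical saddle connections.

Let $\mathcal{MF}$ be the space of nonzero measured foliations, taken up to isotopy and Whitehead moves. Let $v(q)\in\mathcal{MF}$ be the vertical foliation of $q$, with transverse measure $|\operatorname{Re}\sqrt q|$. Two foliations $\lambda,\mu$ *fill* if $i(\lambda,\cdot)+i(\mu,\cdot)$ is positive on $\mathcal{MF}$. We call a foliation *regular* if it is uniquely ergodic and is the vertical foliation of a principal differential without vertical saddle connections.

We will use the following standard results.

**Theorem 2.4.**

1. ([HM], [G]) For $X\in\mathcal T$ and $\lambda\in\mathcal{MF}$ there is a unique differential $q(X,\lambda)$ on $X$ with vertical foliation $\lambda$. This defines a $\Gamma$-equivariant homeomorphism $\mathcal T\times\mathcal{MF}\to\mathcal Q$.
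2. ([GM]) If $\lambda,\mu$ fill, there is a unique $X_{\lambda\mu}\in\mathcal T$ with $q(X_{\lambda\mu},\lambda)=-q(X_{\lambda\mu},\mu)$. The map $q\mapsto(v(q),v(-q))$ is a homeomorphism from $\mathcal Q$ onto the open set of filling pairs.
3. ([HM], [Ma], [V]) The periods of $\sqrt q$, on the double cover branched at the zeros and poles, are local coordinates on the set of principal differentials. Their real parts are constant along any path of principal differentials on which $v(q)$ is constant.
4. ([Ma], [R]) Regular foliations are dense in $\mathcal{MF}$. A regular foliation fills with every foliation that is not a multiple of it.

In homogeneous coordinates, a differential in $\mathcal Q$ has the form
$$q=\frac{P(x,y)}{F(x,y)}\,(y\,dx-x\,dy)^2.$$
Here $F$ is a form of degree $n$ vanishing at the marked points, and $P$ is a form of degree $n-4$. We call the roots of $P$ the *roots* of $q$. The multiplicity of a root is the order of $q$ at that point, plus one if the point is marked.

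The discriminants of $P$ and $F$ are $SL_2$-invariant, of degrees $2(n-5)$ and $2(n-1)$ in the coefficients. Hence
$$I(q)=\frac{\operatorname{disc}(P)^{\,n-1}}{\operatorname{disc}(F)^{\,n-5}}$$
is a well-defined $\Gamma$-invariant holomorphic function on $\mathcal Q$. It vanishes exactly when $q$ has a multiple root, and
$$I(zq)=z^{2(n-1)(n-5)}I(q)\qquad(z\in\mathbb C^*).\tag{2.1}$$
In particular $I(-q)=I(q)$.

**Definition 2.5.** A foliation $\lambda$ is *unbranched* if $I(q(X,\lambda))\ne0$ for all $X\in\mathcal T$.

**Lemma 2.6.** If each component of the critical graph of $q$ contains at most one root, counted with multiplicity, then $v(q)$ is unbranched. If $q$ is principal and has no vertical saddle connection, then every differential with the same vertical foliation is principal.

*Proof.* A Whitehead move preserves the components of the critical graph. It also preserves the sum of the orders and the number of marked points on each component, and hence the number of roots there. This proves the first statement. In the second case no Whitehead move is possible.

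Call a principal differential *generic* if no saddle connection joining two distinct zeros is parallel to another saddle connection. The next lemma is a special case of the classification in [Bo]. We include a proof.

**Lemma 2.7.** Almost every principal differential is generic.

*Proof.* Let $\gamma\neq\gamma'$ be parallel saddle connections, with $\gamma$ joining distinct zeros. Their preimages in the double cover, oriented by $\sqrt q$, are cycles $\hat\gamma,\hat\gamma'$ whose periods are nonzero and have real ratio. It suffices to prove that these cycles are linearly independent. Indeed, the ratio condition then defines a null set in period coordinates, and there are only countably many pairs of integral classes.

We claim that each component of the complement of $\gamma\cup\gamma'$ contains at least two poles. This is clear if the complement is connected. Otherwise $\gamma'$ or $\gamma\cup\gamma'$ is a Jordan curve whose angles on both sides are at least $\pi$, and the claim follows from the Gauss–Bonnet formula.

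So there is an arc between two poles that crosses $\gamma$ once, and misses $\gamma'$ and all other zeros and poles. Its preimage is a closed curve $\hat\alpha$ disjoint from $\hat\gamma'$. The covering involution reverses both $\hat\alpha$ and $\hat\gamma$, so their two intersection points have the same sign. Thus $\hat\alpha\cdot\hat\gamma=\pm2$ and $\hat\alpha\cdot\hat\gamma'=0$. Since $\hat\gamma'\neq0$ in homology, the two cycles are independent.

## §3. The stable commutator length

In this section we prove Theorem 1. The lower bound comes from Theorem 3.3 and the upper bound from Theorem 3.5.

For an unbranched foliation $\lambda$ and $X,Y\in\mathcal T$, let $2\pi(n-1)\,u_\lambda(X,Y)$ be the change in $\arg I(q(Z,\lambda))$ as $Z$ moves from $X$ to $Y$. This does not depend on the path, because $\mathcal T$ is contractible. We have
$$u_\lambda(X,Y)+u_\lambda(Y,Z)=u_\lambda(X,Z),\qquad u_{f\lambda}(fX,fY)=u_\lambda(X,Y)\quad(f\in\Gamma).$$
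Rescaling $\lambda$ does not change $u_\lambda$. Identify $\mathcal T$ with a Euclidean space and use straight paths. Then Theorem 2.4(1) shows that $u_\lambda(X,Y)$ is jointly continuous in $X$, $Y$ and the unbranched foliation $\lambda$.

Fix a base point $X_0\in\mathcal T$. For unbranched $\lambda,\mu$ that fill, set
$$\kappa(\lambda,\mu)=u_\lambda(X_0,X_{\lambda\mu})-u_\mu(X_0,X_{\lambda\mu}).$$
If $\lambda$ and $\mu$ are proportional, set $\kappa(\lambda,\mu)=0$. The function $\kappa$ is antisymmetric. It is also unchanged when $\lambda$ or $\mu$ is rescaled: as $X_{\lambda\mu}$ moves, the two differentials remain negatives of each other, and so have the same value of $I$. From the properties of $u$ we get
$$\kappa(f\lambda,f\mu)=\kappa(\lambda,\mu)+u_{f\lambda}(X_0,fX_0)-u_{f\mu}(X_0,fX_0).\tag{3.1}$$
Finally, put
$$c(\lambda,\mu,\nu)=\kappa(\lambda,\mu)+\kappa(\mu,\nu)+\kappa(\nu,\lambda).$$
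This does not depend on $X_0$, and it vanishes if two of the three foliations are proportional.

The following lemma is our substitute for Kneser's inequality.

**Lemma 3.1.** Let $q$ be a generic differential on $X$, and take $X_0=X$. Put $\lambda_\theta=v(e^{i\theta}q)$, and let $\nu$ be a regular foliation that is not a multiple of any $\lambda_\theta$. Let $\Theta\subset\mathbb R$ be the set of $\theta$ for which $e^{i\theta}q$ has no vertical saddle connection. Then
$$V(\theta)=\kappa(\lambda_\theta,\nu)+\frac{(n-5)\theta}{\pi}$$
is a nondecreasing function on $\Theta$.

*Proof.* The complement of $\Theta$ is countable, and $\lambda_\theta$ is unbranched for $\theta\in\Theta$ by Lemma 2.6. Write $Y_\theta=X_{\lambda_\theta\nu}$. This point is defined and continuous for all real $\theta$.

Modulo $2\pi$, we have
$$2\pi(n-1)\,\kappa(\lambda_\theta,\nu)\equiv\arg I(q(X,\nu))-\arg I(e^{i\theta}q).$$
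By (2.1), $V$ therefore takes its values in one coset of $\frac1{n-1}\mathbb Z$. So it suffices to show that at every $\theta_0\in\mathbb R$ the one-sided limits of $V$ exist, and that the right limit is at least the left one.

If $\lambda_{\theta_0}$ is unbranched, $V$ extends continuously to $\theta_0$ and is constant nearby. Suppose then that it is not unbranched. By Lemma 2.6, some component of the critical graph of $e^{i\theta_0}q$ contains two zeros. The poles are univalent vertices, so there is a vertical saddle connection joining two distinct zeros. Since $q$ is generic, there is no other vertical saddle connection.

Let $Z_{r,\theta}$, $0\le r\le1$, be the straight path from $X$ to $Y_\theta$, and put
$$p_{r,\theta}=q(Z_{r,\theta},\lambda_\theta),\qquad p_r=p_{r,\theta_0}.$$
As $(r,\theta)$ varies, the roots of $p_{r,\theta}$ sweep out a multisection. Its branch points are the zeros of $I(p_{r,\theta})$, and a jump of $V$ counts them with sign.

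The vertical foliation of $p_r$ is Whitehead equivalent to that of $p_0=e^{i\theta_0}q$. So $p_r$ has $n$ simple poles, and there are two possibilities. Either $p_r$ is principal and has exactly one vertical saddle connection, which joins two zeros. Or it has one double zero, its other zeros are simple, and it has no vertical saddle connection. Let $\Lambda_r$ be the saddle connection or the double zero.

Choose a closed disc $\Delta_r$ that contains $\Lambda_r$ in its interior and contains no other zero or pole. For $p$ in a small neighborhood $U_r$ of $p_r$, the disc contains two zeros of $p$, counted with multiplicity. Hence
$$w(p)=\frac12\oint_{\partial\Delta_r}\sqrt p$$
is a holomorphic function on $U_r$, defined up to sign. We take $U_r$ to be a product $A\times B\subset\mathcal T\times\mathcal{MF}$ with $A$ an open ball. After shrinking $U_r$, the function $w$ has three properties.

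(a) *The quotient $I/w^{n-1}$ is holomorphic and nowhere zero on $U_r$.* If $\Lambda_r$ is a segment, neither function vanishes at $p_r$. If $\Lambda_r$ is a double zero, the local normal form of [HM] gives $p=(\zeta^2-\eta)\,d\zeta^2$ near it, where the coordinate $\zeta$ and the number $\eta$ depend holomorphically on $p$. Then $w=\pm\pi i\eta/2$, while $I$ is a unit times $\eta^{n-1}$.

(b) *For $\mu\in B$, the number $\operatorname{Re}w(q(Z,\mu))$ does not depend on $Z\in A$.* For regular $\mu$ this follows from Lemma 2.6 and Theorem 2.4(3). It holds for all $\mu\in B$ by continuity.

(c) *For $r'$ close to $r$, the functions defined by $\Delta_r$ and $\Delta_{r'}$ agree up to sign near $p_{r'}$.* The two zeros of $p_{r'}$ in $\Delta_r$ either coincide or are joined inside $\Delta_r$ by a saddle connection of period $\pm w(p_{r'})$. This connection is the continuation of $\Lambda_r$, or the segment $[-\sqrt\eta,\sqrt\eta]$ in the normal form. By (b), $\operatorname{Re}w(p_{r'})=\operatorname{Re}w(p_r)=0$, so the connection is vertical. In either case $\Lambda_{r'}$ lies inside $\Delta_r$, which proves (c).

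By (c) and the compactness of $[0,1]$, we can choose the signs so that $w(r,\theta)=w(p_{r,\theta})$ is continuous for $0\le r\le1$ and $\theta$ near $\theta_0$. We can also arrange that $w(0,\theta_0)=i\ell$ with $\ell>0$. Then $w(0,\theta)=e^{i(\theta-\theta_0)/2}\,i\ell$, and (b) gives
$$\operatorname{Re}w(r,\theta)=-\ell\sin\frac{\theta-\theta_0}{2}\qquad\text{for all } r.\tag{3.2}$$
At the other end, $p_{1}=-q(Y_{\theta_0},\nu)$ has no multiple root, because $\nu$ is unbranched. Hence $w(1,\theta_0)=i\ell'$ with $\ell'$ real and nonzero.

Let $\delta(\theta)$ be the change in $\arg w(r,\theta)$ as $r$ goes from $0$ to $1$. By (a), and the continuity of $u_\nu(X,Y_\theta)$, the difference $V(\theta)-\delta(\theta)/2\pi$ extends continuously to $\theta_0$. By (3.2), the path $r\mapsto w(r,\theta)$ lies in the open left half-plane when $\theta>\theta_0$, and in the open right half-plane when $\theta<\theta_0$.

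If $\ell'>0$, then $\delta(\theta)\to0$ from both sides. If $\ell'<0$, then $\delta(\theta)\to\pi$ as $\theta$ decreases to $\theta_0$, and $\delta(\theta)\to-\pi$ as $\theta$ increases to $\theta_0$. So $V$ jumps by $0$ or by $+1$ at $\theta_0$. This proves the lemma.

**Proposition 3.2.** If $\lambda,\mu,\nu$ are unbranched and fill pairwise, then $|c(\lambda,\mu,\nu)|\le n-5$.

*Proof.* The function $c$ is continuous on the set of such triples, so it is enough to treat a dense subset. By Theorem 2.4(2) and Lemma 2.7, we may assume that $\lambda=v(q)$ and $\mu=v(-q)$, where $q$ is generic and has no vertical or horizontal saddle connection.

Let $X$ be the surface underlying $q$. The foliations $v(zq)$, $z\in\mathbb C^*$, form a closed nowhere dense subset of $\mathcal{MF}$. Indeed, under Theorem 2.4(1) they correspond to one complex line in the $(n-3)$-dimensional space of differentials on $X$. So we may also assume that $\nu$ is regular and is not one of them.

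Now Lemma 3.1 applies, and $0,\pi,2\pi\in\Theta$. It gives
$$V(0)\le V(\pi)\le V(2\pi)=V(0)+2(n-5).$$
With the base point $X=X_{\lambda\mu}$ we have $\kappa(\lambda,\mu)=0$. Therefore
$$c(\lambda,\mu,\nu)=\kappa(\mu,\nu)-\kappa(\lambda,\nu)=V(\pi)-V(0)-(n-5),$$
and the proposition follows.

**Theorem 3.3.** There is a homogeneous quasimorphism $\Phi$ on $\Gamma$ with $D(\Phi)\le2(n-1)$ and
$$\Phi(t_k)=\frac{4k(n-k)-6(n-1)}{n-5}\qquad(2\le k\le n-2).$$
In particular $\Phi(\sigma)=1$, $\Phi(t_3)=6$, and $\Phi(t_k)\ge6$ for $3\le k\le n-3$.

*Proof.* Fix a regular foliation $\lambda$ and define
$$\varphi_0(f)=\kappa(\lambda,f\lambda)+u_{f\lambda}(X_0,fX_0).$$
Any two translates of $\lambda$ either fill or are proportional, so this makes sense. For $f,f'\in\Gamma$, formula (3.1) gives
$$\varphi_0(f')=\kappa(f\lambda,ff'\lambda)-u_{f\lambda}(X_0,fX_0)+u_{ff'\lambda}(X_0,ff'X_0).$$
Hence
$$\varphi_0(f)+\varphi_0(f')-\varphi_0(ff')=c(\lambda,f\lambda,ff'\lambda).$$
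By Proposition 3.2, $D(\varphi_0)\le n-5$. The homogenization $\varphi$ of $\varphi_0$ thus has defect at most $2(n-5)$.

Suppose that $f$ fixes an unbranched foliation $\mu$ that fills with $\lambda$. Applying (3.1) to the pair $(\mu,\lambda)$, we find
$$\varphi_0(f)-u_\mu(X_0,fX_0)=c(\lambda,f\lambda,\mu).$$
The right side is bounded independently of $f$. On the stabilizer of $\mu$, the function $f\mapsto u_\mu(X,fX)$ is a homomorphism and does not depend on $X$. Therefore
$$\varphi(f)=u_\mu(X,fX)\qquad\text{for every }X\in\mathcal T.\tag{3.3}$$

Choose nested curves $C_2,\dots,C_{n-2}$, where $C_k$ encloses $k$ marked points. Let $\mu$ be the foliation given by these curves with any positive weights. A differential with vertical foliation $\mu$ has one vertical cylinder for each curve. The components of its critical graph are spines of the complementary regions.

These regions are two discs with two marked points each, and $n-4$ annuli with one marked point each. By the Gauss–Bonnet formula, each disc contains no root and each annulus contains one. So $\mu$ is unbranched by Lemma 2.6. It is fixed by the twist $t_k$ about $C_k$, and (3.3) applies.

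To evaluate (3.3), cut such a differential along the core of the cylinder of $C_k$, and extend both sides by half-infinite cylinders. The inner side becomes a sphere with a differential $q'$ that has a double pole at $\infty$, $k$ marked points and $k-2$ distinct roots. The outer side becomes a sphere with a differential $q''$ that has a double pole at $0$ and carries the remaining marked points and roots. We choose its coordinate so that none of these is at $\infty$.

Plumb the two spheres together in their flat cylindrical coordinates, with a small parameter $\epsilon\in\mathbb C^*$, and call the resulting differential $q_\epsilon$. Changing $|\epsilon|$ only changes the weight of $C_k$ in $\mu$. As $\epsilon$ goes once around a circle $|\epsilon|=\text{const}$, the vertical foliation stays fixed, and the point of $\mathcal T$ moves from $X$ to $t_k^{\pm1}X$. The sign is a matter of convention and is the same for all $k$.

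In a suitable coordinate $z$ on the plumbed sphere, the following holds as $\epsilon\to0$. The differential $q_\epsilon$ converges to $q''$ away from $z=0$. The inner marked points and roots, divided by $\epsilon$, converge to those of $q'$. Take $F$ to be monic in $z$. The leading coefficient of $P$ then has a nonzero limit, and so do
$$\operatorname{disc}(P)\big/\epsilon^{(k-2)(k-3)}\qquad\text{and}\qquad\operatorname{disc}(F)\big/\epsilon^{k(k-1)}.$$
The winding number of $I(q_\epsilon)$ around a small circle is therefore
$$(n-1)(k-2)(k-3)-(n-5)k(k-1)=6(n-1)-4k(n-k).$$
By (3.3), this number is $\pm(n-1)\varphi(t_k)$. With the appropriate sign, $\Phi=\pm\frac{n-1}{n-5}\,\varphi$ has the stated values and defect. This proves the theorem.

We now turn to the upper bound.

**Lemma 3.4.** For each $m\ge2$ there is a branched covering $R:S^2\to S^2$ of degree $2m$, unbranched outside $\{0,1,\infty\}$, with the following property. The set $R^{-1}\{0,1,\infty\}$ consists of two points of local degree $1$, two points of local degree $2$, and $2m-2$ points of local degree $3$.

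*Proof.* In the equilateral triangular lattice, take a parallelogram with sides $1$ and $m$. It consists of $2m$ triangles. Color the lattice points by $0,1,\infty$ so that every triangle has all three colors.

The double of the parallelogram is a sphere with $4m$ triangles. Send each triangle to the upper or lower hemisphere, according to the cyclic order of its colors. Adjacent triangles have opposite cyclic orders, so this is a branched covering of degree $2m$.

The local degree at a vertex is the number of triangles of the parallelogram that meet there. This is $1$ at the two acute corners, $2$ at the two obtuse corners, and $3$ at the other $2m-2$ vertices.

**Theorem 3.5.** Every homogeneous quasimorphism $\varphi$ on $\Gamma$ satisfies
$$(2g+1)\,|\varphi(t_3)|\le3D(\varphi).$$

*Proof.* Take the covering $R$ of Lemma 3.4 with $m=g$. Let $B$ be the pair of pants obtained by removing small open discs about $0,1,\infty$ from the target. The preimage of these discs is a union of disjoint discs, one for each point of $R^{-1}\{0,1,\infty\}$. Choose two distinct points $p',p''$ in one of the two discs on which $R$ has degree one.

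For $b\in B$, the set $R^{-1}(b)\cup\{p',p''\}$ has $2g+2=n$ elements. The monodromy of this family of marked spheres gives a relation $f_0f_1f_\infty=1$ in $\Gamma$.

Each $f_i$ is a product of commuting elements, supported near the discs that lie over $i$. With a suitable orientation of $B$, these elements are as follows.

- A disc of degree $3$ rotates three points by a third of a turn. This is a cube root of $t_3$.
- A disc of degree $2$ gives a half twist $\sigma$.
- In the disc containing $p'$ and $p''$, one point travels once around this pair. This is $t_3t_2^{-1}$, and the two twists commute.
- The other disc of degree $1$ gives the identity.

Adding these contributions, we obtain
$$\varphi(f_0)+\varphi(f_1)+\varphi(f_\infty)=\frac{2g-2}{3}\,\varphi(t_3)+2\varphi(\sigma)+\varphi(t_3)-\varphi(t_2)=\frac{2g+1}{3}\,\varphi(t_3).$$
By Lemma 2.3, the left side has absolute value at most $D(\varphi)$. This proves the theorem.

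We can now prove Theorem 1.

*Proof.* The twist $\tau_j$ maps to $t_{2j+1}^2$. Theorems 2.2 and 3.3 give
$$\operatorname{scl}_{\mathcal H_g}(\tau_j)\ \ge\ \frac{2\,\Phi(t_{2j+1})}{4(n-1)}=\frac{8j(g-j)-(2g+1)}{(2g+1)(2g-3)}.$$
For $j=1$ the right side equals $3/(2g+1)$. On the other hand, Theorems 2.2 and 3.5 give
$$\operatorname{scl}_{\mathcal H_g}(\tau_1)=\sup_\varphi\frac{|\varphi(t_3)|}{D(\varphi)}\ \le\ \frac3{2g+1}.$$
This completes the proof of Theorem 1.

The proof also shows that $D(\Phi)=4g+2$, and that $\Phi$ attains the supremum in Theorem 2.2 for $\tau_1$.

## §4. The number of vanishing cycles

In this section a Lefschetz fibration may have several critical points in one fiber. We call it *semistable* if no vanishing cycle is null-homotopic in the fiber, and *hyperelliptic* if its monodromy lies in $\mathcal H_g$. Such a fibration over a genus $h$ surface, with $s$ singular fibers, is described by a relation
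$$[x_1,y_1]\cdots[x_h,y_h]\,T_1\cdots T_s=1\qquad\text{in }\mathcal H_g.\tag{4.1}$$
Each $T_i$ is a nonempty product of right-handed twists about disjoint essential curves, possibly parallel. These curves are the vanishing cycles. Conversely, every relation of this form comes from such a fibration.

**Proposition 4.1.** If $s\geq1$, then $N_0+12N_1\le(4g+2)(2h-2+s)$.

*Proof.* Regard $\Phi$ as a quasimorphism on $\mathcal H_g$. Since $T_i$ commutes with $\iota$, its vanishing cycles are preserved by $\iota$ up to isotopy, together with their multiplicities. So $T_i$ is a product of commuting elements of the three kinds listed in §2.

By Theorem 3.3, an invariant nonseparating cycle contributes $1$ to $\Phi(T_i)$. A pair of exchanged cycles, both of which are nonseparating, contributes at least $6$. A separating cycle contributes at least $12$. Thus
$$N_0+12N_1\le\sum_i\Phi(T_i).$$
In particular $T_i\ne1$, so (4.1) forces $h+s\ge2$. Now apply Lemma 2.3 with $D(\Phi)=4g+2$.

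**Proposition 4.2.** For every $g\ge2$, equality holds in Proposition 4.1 for a fibration with $h=55$, $s=36$, $N_0=288$ and $N_1=48g$.

*Proof.* Take the covering $R$ of Lemma 3.4 with $m=g+1$. Over the pair of pants $B$, mark the $n$ points of $R^{-1}(b)$ and no others. As in the proof of Theorem 3.5, we get a relation $f_0f_1f_\infty=1$ in $\Gamma$. Together, the three factors consist of two half twists and $2g$ cube roots of twists $t_3$. Since $m\ge3$, each color occurs at a vertex of local degree at least $2$, so no $f_i$ is trivial.

The group $\pi_1(B)$ is free, so the relation lifts to $\tilde f_0\tilde f_1\tilde f_\infty=1$ in $\mathcal H_g$. The element $f_i^6$ is the image of a product $T$ of right-handed twists about disjoint curves. Hence $\tilde f_i^{\,6}$ equals $T$ or $T\iota$, and $\tilde f_i^{\,12}=T^2$. Each half twist in $f_i$ gives twelve nonseparating twists in $T^2$, and each cube root of $t_3$ gives two separating twists.

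Now pass to the covering of $B$ defined by $\pi_1(B)\to H_1(B;\mathbb Z/12)$. It has degree $144$, genus $55$ and $36$ boundary components. Twelve of these lie over each boundary circle of $B$, and each covers it with degree $12$. We obtain a relation (4.1) with
$$N_0=2\cdot12\cdot12=288,\qquad N_1=2g\cdot2\cdot12=48g.$$
Then $N_0+12N_1=144(4g+2)$ and $2h-2+s=144$, as required.

Propositions 4.1 and 4.2 together prove Theorem 2.

We end with two remarks on what Theorem 1 leaves open. For $g\le3$ every separating twist in $\mathcal H_g$ is conjugate to $\tau_1$, so the theorem covers all of them. The first undecided case is $\tau_2\in\mathcal H_4$, where our lower bound is $23/45$. For $g\ge3$, the number $3/(2g+1)$ is also an upper bound for the stable commutator length of $\tau_1$ in the full mapping class group, but our lower bound does not carry over, since $\Phi$ is defined only on $\mathcal H_g$.
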